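\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\tO}{\tilde O}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hmu}{\hat\mu}
\newcommand{\conj}{\textsc{1-vs.-2-Cycles}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Samp}{Samp}
\DeclareMathOperator{\poly}{poly}

\title{Directed Random Walks and PageRank in Optimally Many Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

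\begin{document}
\maketitle

\begin{abstract}
We study random walks and PageRank in directed graphs in the Massively Parallel Computation (MPC) model with strongly sublinear space per machine. With almost linear total space, the best known algorithms, due to \L\k{a}cki, Mitrovi\'c, Onak, and Sankowski, take roughly the square of the number of rounds that suffices in undirected graphs. We remove the square. For a directed graph with $n$ vertices and $m$ edges we show how to
\begin{itemize}
\item sample $N$ independent random walks of length $l$, from arbitrary starting vertices, in $O(\log l+k)$ rounds with $\tO(m+(n^{1+1/k}+N)\,l)$ total space, for every $k\ge1$;
\item compute PageRank with damping factor $1-\eps$, personalized or not, up to error $1/\poly(n)$, in $O(\log\log n+\log1/\eps)$ rounds with $\tO(m+n^{1+o(1)}/\eps)$ total space.
\end{itemize}
Under the \conj{} conjecture, the round complexities $O(\log l)$ and $O(\log\log n+\log 1/\eps)$ are optimal, even for algorithms with polynomial total space. Both algorithms rest on a variance bound for repeated squaring in which every row is resampled with the same small number of samples. The bound holds for every Markov chain and loses only a factor of $O(\log l)$.
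\end{abstract}

\section{Introduction}

Random walks are used to rank the vertices of a graph, to cluster it, and to test its properties, often when the graph is too large for one machine. The natural way to generate a walk of length $l$ in parallel is doubling: one prepares short walks in advance and joins them in pairs, $\log l$ times. The resulting walks are independent if no prepared piece is used twice. To arrange this, one has to know beforehand how many walks will pass through each vertex.

\L\k{a}cki, Mitrovi\'c, Onak, and Sankowski~\cite{LMOS20} used the fact that in an undirected graph the degrees supply this information. In the MPC model with strongly sublinear space per machine, they sample undirected walks in $O(\log l)$ rounds and approximate undirected PageRank in $O(\log\log n+\log1/\eps)$ rounds. In a directed graph, predicting the traffic is essentially the PageRank problem itself. They solve it by deforming an undirected graph into the directed one in many steps. The doubling is repeated in every step, and this squares the number of rounds.

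We show that the doubling need not be repeated. We run it without any knowledge of the traffic and allow pieces to be reused. The walks obtained in this way are strongly correlated, but they are good enough to improve any estimate of the traffic by a large factor, and an improvement requires no new doubling. The cost of learning the traffic is therefore added to the cost of doubling instead of being multiplied by it.

\subsection{Our Results}

Throughout, $G$ is a directed graph with $n$ vertices and $m$ edges, and each machine has space $O(n^\gamma)$ for an arbitrary constant $\gamma\in(0,1)$. The parameters $m$, $l$, $N$, and $1/\eps$ are at most $\poly(n)$. In bounds on space and work, $\tO$ hides factors of $\poly(\log n)$. We begin with random walks.

\begin{theorem}\label{thm:walks}
Let $k\ge1$, let $l$ be a positive integer, and let $(N_v)_{v\in V}$ be nonnegative integers with sum $N\ge 1$. There is an MPC algorithm that samples $N$ independent random walks of length $l$ in $G$, of which $N_v$ start at $v$, in $O(\log l+k)$ rounds and
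\[
\tO\bigl(m+(n^{1+1/k}+N)\,l\bigr)
\]
total space. It is an imperfect sampler (Definition~\ref{def:sampler}) that succeeds with high probability.
\end{theorem}

The algorithm of~\cite{LMOS20}, for equal $N_v$ and for walks short enough to fit on one machine, takes $O(\log^2\log n+\log^2l)$ rounds and $\tO(m+n^{1+o(1)}l^{3.5}+Nl^{2+o(1)})$ space. With $k=\log l$, Theorem~\ref{thm:walks} gives $O(\log l)$ rounds, and $n^{1/k}=n^{o(1)}$ as soon as $l\to\infty$. If $l\ge n^{1/\log\log n}$ and $N\ge n$, or if $N\ge n^{1+1/\log l}$, then the space is $\tO(m+Nl)$, which is the size of the input and the output up to logarithmic factors.

Our second result concerns PageRank.

\begin{theorem}\label{thm:pr}
Let $k\ge1$, let $c$ be a positive constant, and let $\pi$ be the PageRank vector of $G$ with damping factor $1-\eps$ and an arbitrary personalization vector. There is an MPC algorithm that with high probability computes a vector $x$ with $\|x-\pi\|_1\le n^{-c}$. It uses $\tO(m+n^{1+1/k}/\eps)$ total space and
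\[
O\Bigl(\log\log n+\log\frac1\eps+k+\frac{k^2\log(1/\eps)}{\log n}\Bigr)
\]
rounds. In particular, $k=\log\log n$ gives $O(\log\log n+\log1/\eps)$ rounds and $\tO(m+n^{1+o(1)}/\eps)$ space.
\end{theorem}

The last term in the round complexity can be dropped if $k\le\sqrt{\log n}$ or $\eps\ge n^{-1/k}$. Every entry of the ordinary PageRank vector is at least $\eps/n$. Hence, for $c$ large enough, $x$ is a $(1+\alpha)$-approximation at every vertex, for any $\alpha\ge1/\poly(n)$. For this task the algorithm of~\cite{LMOS20} takes $\tO(\log^2\log n+\log^21/\eps)$ rounds and $\tO(m/\alpha^2+n^{1+o(1)}/(\eps^{3.5}\alpha^2))$ space.

Both round complexities are conditionally optimal.

\begin{theorem}\label{thm:lower}
Assume the \conj{} conjecture, as stated in Section~\ref{sec:lower}. Then no MPC algorithm with polynomially many machines can, with probability at least $2/3$,
\begin{enumerate}
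\item[(i)] sample a walk of length $l=l(n)\to\infty$ from every vertex in $o(\log l)$ rounds, or
\item[(ii)] approximate all entries of the ordinary PageRank vector, for $\eps=\eps(n)\le1/2$, within a constant factor in $o(\log\log n+\log1/\eps)$ rounds.
\end{enumerate}
\end{theorem}

\paragraph{The factor $n^{1/k}$.}
One would like to have the optimal number of rounds with only polylogarithmic overhead in space, also for short walks in sparse graphs. We do not settle whether this is possible. We do prove that it is impossible for personalized PageRank algorithms that move mass along shortcuts chosen independently of the personalization vector, as ours does. For constant $\eps$, such an algorithm needs $n^{1+\Omega(1/k)}/\log^2 n$ shortcuts to finish in $O(k)$ moves (Theorem~\ref{thm:shortcut}). This is not a lower bound for general MPC algorithms.

\paragraph{Random walks in PRAM.}
When polylogarithmic depth is allowed, the factor $n^{1/k}$ disappears. The following bound is optimal up to logarithmic factors for $N\ge n$.

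\begin{corollary}\label{cor:pram}
The walks in Theorem~\ref{thm:walks} can be sampled on a PRAM in depth $\poly(\log n)$ with $\tO(m+(n+N)\,l)$ work.
\end{corollary}

\subsection{Previous Research}

\paragraph{Random walks in MPC.}
Bahmani, Chakrabarti, and Xin~\cite{BCX11} use doubling to build a walk from every vertex in $O(\log l)$ rounds, without independence between the walks. Our sketches are a variant of this kind of doubling. Independent walks were obtained for regular undirected graphs in~\cite{ASW19} and for all graphs in~\cite{LMOS20}. Kapralov, Lattanzi, Nouri, and Tardos~\cite{KLNT21} sample $N$ walks from prescribed vertices of an \emph{undirected} graph in $O(\log l\cdot\log_\lambda N)$ rounds and $\tO(m\lambda l^4+N\lambda l)$ space, for a parameter $\lambda$. For $N=n^{\Theta(1)}$, Theorem~\ref{thm:walks} replaces this product by the sum $O(\log l+\log_\lambda N)$, and it allows directed graphs. We borrow from~\cite{KLNT21} the idea of discovering the frequently visited vertices in stages, at geometrically decreasing frequencies. Our final stitching step is that of~\cite{LMOS20}, with different budgets.

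\paragraph{PageRank.}
Das Sarma, Molla, Pandurangan, and Upfal~\cite{DMPU15} approximate directed PageRank in $O(\eps^{-1}\log n)$ rounds. Luo~\cite{Luo19} reaches $O(\log\log n)$ rounds for undirected graphs in the congested clique, and Hou, Chen, Wang, and Wei~\cite{HCWW21} study personalized PageRank queries in MPC. See~\cite{YWW24} for a survey. To our knowledge, the bounds of~\cite{LMOS20} have remained the best ones for directed graphs in our regime. For sequential and PRAM algorithms based on linear algebra, where the goal is small work, see~\cite{CKP17,LST26}.

\paragraph{Error reduction.}
Applying a Monte Carlo method to the residual of the current solution goes back to Halton~\cite{Hal62}; related variance reduction for PageRank appears in~\cite{LLD23}. Sparsified squaring followed by Richardson iteration is central to Laplacian solvers~\cite{PS14,CKP17} and to space-bounded derandomization~\cite{AKM20}, where it has also been combined with a tree of time intervals~\cite{CHL23}. Those works approximate matrix powers in an operator norm. Our sketches are poor approximations in that sense. We control only their effect on one vector at a time, in mean square.

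\section{Preliminaries}

The graph $G=(V,E)$ may have loops and parallel edges. As in~\cite{LMOS20}, every vertex has at least one outedge. The transition matrix of the random walk on $G$ is $P$. Logarithms are binary, and $n$ is sufficiently large. \emph{With high probability} means with probability at least $1-n^{-c}$, for any constant $c$ fixed in advance.

Measures on $V$, possibly signed, are row vectors, and test functions are column vectors. The indicator column of $v$ is $\one_v$. Inequalities between vectors and squares of vectors are taken coordinatewise. Thus $(xh)^2$ is the square of a number, while $xh^2=\sum_vx(v)h(v)^2$. A matrix is \emph{substochastic} if it is nonnegative and its row sums are at most $1$. If $M\ge0$ has row sums at most $s$, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
(Mh)^2\le s\,Mh^2 .
\end{equation}

\begin{definition}[\cite{LMOS20}]\label{def:sampler}
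An \emph{imperfect sampler} for a distribution $p$ either reports failure or returns an outcome, and it returns each outcome $\omega$ with probability at most $p(\omega)$.
\end{definition}

\subsection{The MPC Model}

The input is spread over machines with $O(n^\gamma)$ words of $O(\log n)$ bits each~\cite{KSV10}. In a round, every machine computes locally and then sends and receives $O(n^\gamma)$ words. The \emph{total space} is the combined memory of the machines. A machine can draw a uniformly random integer from a given range.

Sorting and prefix sums of $\poly(n)$ records take $O(1)$ rounds and linear total space~\cite{GSZ11}. By standard reductions to these two operations, the following also take $O(1)$ rounds and space linear in their input and output: making prescribed numbers of copies of records; summing, minimizing, or numbering the records with a common key; and answering a batch of lookups by key or by predecessor. In particular, in $O(1)$ rounds we can multiply a vector by a sparse matrix, and we can draw any batch of $p$ random outedges in space $O(m+p)$.

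\subsection{PageRank}

Let $\eps\in(0,1)$ and let $\sigma$ be a probability distribution on $V$, called the \emph{personalization vector}. The PageRank vector is the unique solution of
\[
\pi=\eps\sigma+(1-\eps)\pi P,\qquad\text{that is,}\qquad \pi=\eps\sum_{t\ge0}(1-\eps)^t\sigma P^t .
\]
\emph{Ordinary} PageRank is the case in which $\sigma$ is uniform.

\subsection{Relevant Concentration Bounds}

If $X$ is a sum of independent random variables with values in $[0,1]$, $U\ge\E X$, and $\zeta\in(0,1]$, then the Chernoff bound states that $\Pr[X>(1+\zeta)U]\le\exp(-\zeta^2U/3)$. Together with Chebyshev's inequality, it implies that the median of $\Theta(\log n)$ independent copies of a random variable $Z$ is within $2\sqrt{\Var Z}$ of $\E Z$ with high probability.

\section{Overview of Our Techniques}

\paragraph{Doubling with reuse.}
A \emph{sketch} of $P^d$ stores $\lambda$ endpoints of walks for every vertex. To double the length, each vertex $\lambda$ times picks a random stored endpoint of its own in one sketch, and then a random stored endpoint of that vertex in a second sketch. Much-visited vertices have their samples reused, so multiplying a vector by a sketch introduces noise. One might expect the variance to grow linearly with $d$, since noise enters at every step. We charge the noise entering during a time interval to the variance of a martingale over that interval. These charges telescope within each level of the doubling, so the total is proportional to $(\log d)/\lambda$. This is done in Section~\ref{sec:sketch}.

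\paragraph{Random walks.}
To set the budgets for stitching we need the distributions $\mu_t=\sigma P^t$ for all $t\le l$. Suppose that we already know $\mu_t(v)$ wherever it exceeds $\tau$, and call these pairs $(v,t)$ heavy. We decompose a walk at its \emph{last} visit to a heavy pair. The mass leaving that pair is known, and the rest of the walk sees only pairs of mass at most $\tau$, where reuse does little harm. So the stored walks, cut at their first heavy pair, reveal all pairs of mass at least about $\tau/\lambda$. Cutting stored walks takes $O(1)$ rounds. With $\lambda\approx n^{1/k}$, the threshold drops below $1/n$ after $O(k)$ stages (Section~\ref{sec:walks}).

\paragraph{PageRank.}
Here we use signed corrections, which yield high precision. Let $Q=(1-\eps)P$, and let $e$ be the unknown error of the current solution. The residual $r=e-eQ$ can be computed exactly, and $\sum_{t<l}rQ^t\approx e$. We evaluate this sum with sketches along a shallow tree. Every partial sum equals $e-eQ^d$ for some $d$, so the sketches are applied only to vectors that are about as small as $e$. Their noise is then much smaller than $e$, and the iteration converges geometrically (Section~\ref{sec:pr}).

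\section{Sketching Products of Transition Matrices}\label{sec:sketch}

In this section $l=2^J\ge2$, the matrices $Q_1,\dots,Q_l$ are substochastic, and $Q_{a,b}=Q_{a+1}\cdots Q_b$, with $Q_{a,a}=I$. We also fix nonnegative row vectors $\psi_0,\dots,\psi_l$ such that
\begin{equation}\label{eq:ref}
\psi_{t-1}Q_t\le\psi_t\qquad(1\le t\le l).
\end{equation}
They appear only in the analysis. For a column vector $h$ and $a\le b$, let
\[
\cE_{a,b}(h)=\psi_bh^2-\psi_a(Q_{a,b}h)^2 .
\]
By~\eqref{eq:cs} and~\eqref{eq:ref},
\begin{equation}\label{eq:energy}
0\le\psi_a\bigl(Q_{a,b}h^2-(Q_{a,b}h)^2\bigr)\le\cE_{a,b}(h)\le\psi_bh^2 .
\end{equation}
Directly from the definition, for $a\le c\le b$,
\begin{equation}\label{eq:add}
\cE_{a,b}(h)=\cE_{a,c}(Q_{c,b}h)+\cE_{c,b}(h).
\end{equation}

\begin{definition}
A random row vector $x$ is \emph{$\rho$-spread at time $a$} if $\E[(xQ_{a,t}\one_v)^2]\le\rho\,\psi_t(v)$ for all $v\in V$ and $a\le t\le l$.
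\end{definition}

If $x$ is $\rho$-spread at time $a$, then $xQ_{a,c}$ is $\rho$-spread at time $c$. Adding noise has the following effect.

\begin{observation}\label{obs:spread}
Let $x$ be $\rho$-spread at time $c$. Let $y$ satisfy $\E[y\mid x]=0$ and $\E[(yh)^2]\le\rho'\psi_ch^2$ for all $h$. Then $x+y$ is $(\rho+\rho')$-spread at time $c$.
\end{observation}

\begin{proof}
Let $h=Q_{c,t}\one_v$. Since $0\le h\le1$, we have $\psi_ch^2\le\psi_ch\le\psi_t(v)$. The claim follows from $\E[((x+y)h)^2]=\E[(xh)^2]+\E[(yh)^2]$.
\end{proof}

\subsection{The Variance of a Sketch}

Fix a positive integer $\lambda$. A \emph{draw} from row $v$ of a substochastic matrix $M$ equals $u$ with probability $M(v,u)$, and equals $\bot$ with the remaining probability. Make $\lambda$ draws from each row, all independently. Let $\Samp(M)$ be the matrix whose entry $(v,u)$ is the fraction of the draws from row $v$ that equal $u$. It is substochastic and has expectation $M$. For fixed $x$ and $h$,
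\begin{equation}\label{eq:samp}
\Var\bigl(x\Samp(M)h\bigr)=\frac1\lambda\sum_vx(v)^2\,\bigl(Mh^2-(Mh)^2\bigr)(v).
\end{equation}

\begin{definition}
A \emph{sketch} of the interval $(a,a+1]$ is $\Samp(Q_{a+1})$. A sketch of a longer interval $(a,b]$ is $\Samp(A'A'')$, where $A'$ and $A''$ are independent sketches of $(a,c]$ and $(c,b]$, and $c=\lfloor(a+b)/2\rfloor$.
\end{definition}

We store a sketch as the list of its $n\lambda$ draws. A draw from row $v$ of $A'A''$ takes two lookups: pick a uniformly random stored draw $u$ from row $v$ of $A'$ and, unless $u=\bot$, a uniformly random stored draw from row $u$ of $A''$. Hence, given the draws from the matrices $Q_t$, a sketch of $(a,b]$ is built in $O(\log l)$ rounds and $O(n\lambda(b-a))$ space. By induction, its expectation is $Q_{a,b}$.

\begin{lemma}\label{lem:sketch}
Let $\lambda\ge4J^2$ and $\beta=2(J+1)/\lambda$. Let $A$ be a sketch of $(a,b]$, and let $x$ be independent of $A$ and $\rho$-spread at time $a$. Then for every $h$,
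\[
\E\bigl[(x(A-Q_{a,b})h)^2\bigr]\le\beta\rho\,\cE_{a,b}(h).
\]
\end{lemma}

\begin{proof}
We show by induction on $i\le J$ that if $b-a\le2^i$, then the bound holds with $\beta_i=2(i+1)/\lambda$ in place of $\beta$. For $b-a=1$ this follows from~\eqref{eq:samp}, from $\E[x(v)^2]\le\rho\psi_a(v)$, and from~\eqref{eq:energy}.

Otherwise $A=\Samp(A'A'')$, and $x(A-Q_{a,b})h=X_1+X_2+X_3$, where
\[
X_1=x(A'-Q_{a,c})Q_{c,b}h,\qquad X_2=xA'(A''-Q_{c,b})h,\qquad X_3=x(A-A'A'')h .
\]
We have $\E[X_2\mid x,A']=0$ and $\E[X_3\mid x,A',A'']=0$, so the three terms are orthogonal. We bound them in turn.

By the induction hypothesis, $\E X_1^2\le\beta_{i-1}\rho\,\cE_{a,c}(Q_{c,b}h)$.

Write $xA'=xQ_{a,c}+x(A'-Q_{a,c})$. By the induction hypothesis, \eqref{eq:energy}, and Observation~\ref{obs:spread}, this vector is $(1+\beta_{i-1})\rho$-spread at time $c$. It is independent of $A''$, so $\E X_2^2\le\beta_{i-1}(1+\beta_{i-1})\rho\,\cE_{c,b}(h)$.

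The matrix $M=A'A''$ is independent of $x$ and has expectation $Q_{a,b}$. By Jensen's inequality,
\[
0\le\E\bigl[Mh^2-(Mh)^2\bigr]\le Q_{a,b}h^2-(Q_{a,b}h)^2 .
\]
So~\eqref{eq:samp} and~\eqref{eq:energy} give $\E X_3^2\le(\rho/\lambda)\,\cE_{a,b}(h)$.

By~\eqref{eq:add}, the three bounds sum to at most $(\beta_{i-1}+\beta_{i-1}^2+1/\lambda)\rho\,\cE_{a,b}(h)$. Finally, $\beta_{i-1}^2=4i^2/\lambda^2\le1/\lambda$ and $\beta_{i-1}+2/\lambda=\beta_i$.
\end{proof}

\subsection{Summing over All Starting Times}

Given row vectors $r_1,\dots,r_l$, let
\[
R_{a,b}=\sum_{a<s\le b}r_sQ_{s,b}.
\]
We estimate $R_{0,l}$ by the call $\textsc{Sum}(0,l)$ of Algorithm~\ref{alg:sum}. Its parameter $B\ge2$ is a power of two. The recursion tree has depth $D=\lceil\log_Bl\rceil\le J$. All sketches used in the recursion are independent of each other.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Function{Sum}{$a,b$}
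\If{$b=a+1$} \Return $r_b$ \EndIf
\State Split $(a,b]$ into $p=\min\{B,b-a\}$ equal intervals, with endpoints $a=c_0<\dots<c_p=b$.
\State Compute $Y_j\gets\textsc{Sum}(c_{j-1},c_j)$ for all $1\le j\le p$ in parallel.
\State Let $A_j$ be a sketch of $(c_j,b]$ for $j<p$, and let $A_p=I$.
\State \Return $\sum_jY_jA_j$
\EndFunction
\end{algorithmic}
\caption{An estimator of $R_{a,b}$ with branching factor $B$.}\label{alg:sum}
\end{algorithm}

\begin{lemma}\label{lem:sum}
Let $\lambda\ge4B(J+1)^2$. Suppose that $r=(r_1,\dots,r_l)$ is independent of the sketches, and that $R_{a,b}$ is $\rho$-spread at time $b$ for all $a<b$. Then $Y=\textsc{Sum}(0,l)$ satisfies $\E[Y\mid r]=R_{0,l}$ and, for every $h$,
\[
\E\bigl[((Y-R_{0,l})h)^2\bigr]\le\frac{4B(J+1)^2}{\lambda}\,\rho\,\psi_lh^2 .
\]
\end{lemma}

\begin{proof}
Let $\beta$ be as in Lemma~\ref{lem:sketch}, and note that $2DB\beta\le4B(J+1)^2/\lambda\le1$. We show by induction on the height $d$ of $(a,b]$ in the recursion tree that $Y=\textsc{Sum}(a,b)$ satisfies $\E[Y\mid r]=R_{a,b}$ and
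\begin{equation}\label{eq:sumind}
\E\bigl[((Y-R_{a,b})h)^2\bigr]\le2dB\beta\rho\,\cE_{a,b}(h).
\end{equation}
By~\eqref{eq:energy}, this implies the lemma. For $d=0$ we have $Y=R_{a,b}$. For $d\ge1$, let $R_j=R_{c_{j-1},c_j}$. Then
\[
(Y-R_{a,b})h=\sum_j(Y_j-R_j)Q_{c_j,b}h+\sum_jY_j(A_j-Q_{c_j,b})h .
\]
Given $r$, the terms of the first sum are independent and have mean zero. Given $r$ and all the $Y_j$, the same holds for the second sum. So $\E[Y\mid r]=R_{a,b}$, and all $2p$ terms are orthogonal.

By the induction hypothesis and~\eqref{eq:add}, the first sum has second moment at most
\[
2(d-1)B\beta\rho\sum_j\cE_{c_{j-1},c_j}(Q_{c_j,b}h)=2(d-1)B\beta\rho\,\cE_{a,b}(h).
\]
By the induction hypothesis and Observation~\ref{obs:spread}, $Y_j$ is $2\rho$-spread at time $c_j$. It is independent of $A_j$. By Lemma~\ref{lem:sketch}, each of the at most $B$ terms of the second sum has second moment at most $2\beta\rho\,\cE_{c_j,b}(h)\le2\beta\rho\,\cE_{a,b}(h)$. This proves~\eqref{eq:sumind}.
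\end{proof}

\section{Sampling Random Walks}\label{sec:walks}

We may round $l$ up and truncate the walks at the end, so we assume that $l=2^J\ge2$. The main step towards Theorem~\ref{thm:walks} is to estimate where the walks will be at each time.

\begin{lemma}\label{lem:loads}
Let $k\ge1$ and $\theta\in[1/n,1/2]$. Let $\sigma\ge0$ be a vector with $\|\sigma\|_1\le1$ whose entries are binary fractions with $O(\log n)$ bits, and let $\mu_t=\sigma P^t$. In $O(\log l+k)$ rounds and $\tO(m+n^{1+1/k}l/\theta^3)$ total space, one can compute vectors $\hmu_0,\dots,\hmu_l$ such that with high probability
\[
|\hmu_t(v)-\mu_t(v)|\le\theta\,\bigl(\mu_t(v)+1/n\bigr)\qquad\text{for all $v\in V$ and $0\le t\le l$.}
\]
\end{lemma}

\subsection{Estimating the Distributions}

Let $\Gamma$ be the least power of two that exceeds $n^{1/k}$, and put
\[
K=\lceil\log_\Gamma(n/\theta)\rceil,\qquad\delta=\frac{\theta}{2K},\qquad T=\frac{128\,\Gamma^K}{\delta^2}.
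\]
Let $\lambda$ be the least power of two that is at least $2^{12}(J+1)^2\Gamma/\delta^2$. Note that $K=O(\min\{k,\log n\})$, that $\Gamma^K\le\Gamma n/\theta$, and that
\begin{equation}\label{eq:delta}
1-\theta\le(1-\delta)^K\le(1+\delta)^K\le1+\theta .
\end{equation}

A \emph{node} is a pair $(v,t)$ with $v\in V$ and $0\le t\le l$. A walk over the interval $(a,b]$ is a walk $v_a,\dots,v_b$ in $G$. It visits the nodes $(v_s,s)$ for $a\le s\le b$.

\paragraph{Bundles.}
A \emph{bundle} for $(a,b]$ consists of $\lambda$ walks over $(a,b]$ from each vertex. It is built like a sketch, except that entire walks are stored. If $b=a+1$, the walks are independent random outedges. Otherwise we build independent bundles for the two halves of $(a,b]$. Each new walk from $v$ is a uniformly random walk from $v$ in the first bundle, followed by a uniformly random walk from its endpoint in the second bundle.

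\paragraph{Routes.}
Consider the complete binary tree of intervals with root $(0,l]$. For $1\le s\le l$, follow the path from the leaf $(s-1,s]$ to the root, and list the right siblings of those intervals on the path that are left children. This list $\mathcal I_s$ partitions $(s,l]$, from left to right, into at most $J$ intervals.

A \emph{route system} consists of an independent bundle for every right child in the tree, and of $\lambda$ \emph{routes} from every node $(v,s)$ with $s\ge1$. A route starts at $v$ and, for each interval of $\mathcal I_s$ in turn, follows a uniformly random walk from its current vertex in the bundle for that interval. All these choices are independent. A route is stored as at most $J$ pointers. Hence a route system is built in $O(\log l)$ rounds and takes $O(n\lambda lJ)$ space.

\paragraph{The algorithm.}
Algorithm~\ref{alg:loads} maintains a set $H$ of \emph{heavy} nodes. The other nodes are \emph{light}, and $\hmu$ is zero on them.

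\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Function{EstimateDistributions}{$G,\sigma,l$}
\State Build $\Theta(K\log n)$ independent route systems in parallel.
\State $H\gets V\times\{0\}$; \ $\hmu_0\gets\sigma$; \ $\hmu_t\gets0$ for $t\ge1$.
\For{$j\gets1,\dots,K$}
\State Run \textsc{Explore} independently on $\Theta(\log n)$ unused route systems, in parallel.
\State Let $\bar Z$ be the coordinatewise median of the results.
\ForAll{light nodes $(v,t)$ with $\bar Z_t(v)\ge\Gamma^{-j}/4$}
\State Add $(v,t)$ to $H$ and set $\hmu_t(v)\gets\bar Z_t(v)$.
\EndFor
\EndFor
\State \Return $\hmu$
\EndFunction
\Statex
\Function{Explore}{$H,\hmu$}
\State $r_s\gets0$ for $1\le s\le l$.
\ForAll{heavy nodes $(u,s-1)$ with $s\le l$}
\State Let $p$ be the least power of two that is at least $\max\{1,T\hmu_{s-1}(u)\}$.
\State Draw $p$ new random outedges of $u$.
\State For each of these edges $uv$ such that $(v,s)$ is light, add $\hmu_{s-1}(u)/p$ to $r_s(v)$.
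\EndFor
\ForAll{light nodes $(v,s)$ and all routes from $(v,s)$}
\State Credit $r_s(v)/\lambda$ to every node of the route before its first heavy node, including $(v,s)$.
\EndFor
\State \Return $Z$, where $Z_t(v)$ is the total credit of $(v,t)$.
\EndFunction
\end{algorithmic}
\caption{Estimating $\mu_t=\sigma P^t$ for all $t\le l$.}\label{alg:loads}
\end{algorithm}

\subsection{Proof of Lemma~\ref{lem:loads}}

We show that with high probability the following invariant holds after $j$ stages:
\begin{equation}\label{eq:inv}
\begin{aligned}
&(1-\delta)^j\mu_t(v)\le\hmu_t(v)\le(1+\delta)^j\mu_t(v)&&\text{if $(v,t)$ is heavy,}\\
&\mu_t(v)\le\Gamma^{-j}&&\text{if $(v,t)$ is light.}
\end{aligned}
\end{equation}
It holds for $j=0$. Fix $j<K$, and condition on an outcome of the first $j$ stages that satisfies~\eqref{eq:inv}. The unused route systems are independent of this outcome. Let $\tau=\Gamma^{-j}$ and $\tau'=\tau/\Gamma$.

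Let $Q_t$ be the matrix $P$ with column $v$ set to zero whenever $(v,t)$ is heavy. Define $z_0=0$ and $z_t=(\hmu_{t-1}+z_{t-1})Q_t$. The vectors in \textsc{Explore} satisfy $\E r_s=\hmu_{s-1}Q_s$, and so
\begin{equation}\label{eq:z}
z_t=\sum_{1\le s\le t}(\E r_s)\,Q_{s,t}.
\end{equation}
At a heavy node, $\hmu_t+z_t$ equals $\hmu_t$. At a light node it equals $z_t$, which there coincides with $(\hmu_{t-1}+z_{t-1})P$. All nodes at time $0$ are heavy. By induction on $t$,
\begin{equation}\label{eq:zmu}
(1-\delta)^j\mu_t\le\hmu_t+z_t\le(1+\delta)^j\mu_t .
\end{equation}
In particular, $z_t(v)\le2\tau$ at every node.

\begin{lemma}\label{lem:explore}
For every light node $(v,t)$, the output of \textsc{Explore} satisfies $\E Z_t(v)=z_t(v)$ and $\Var Z_t(v)\le\delta^2\tau'z_t(v)/64$.
\end{lemma}

\begin{proof}
Only times up to $t$ matter. So, within this proof, we redefine $Q_s=I$ and $r_s=0$ for $s>t$. We let $\psi_s=z_{\min\{s,t\}}$, which satisfies~\eqref{eq:ref}.

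We first express $Z_t(v)$ through sketches. Define the \emph{outcome} of a walk $v_a,\dots,v_b$ as follows. If $a\ge t$, it is $v_a$. If $a<t$, it is $\bot$ when $(v_s,s)$ is heavy for some $a<s\le\min\{b,t\}$, and it is $v_{\min\{b,t\}}$ otherwise. The outcome of a random edge over $(s-1,s]$ is a draw from $Q_s$. Now consider two walks joined at time $c$. If $c\ge t$, the joined walk has the outcome of the first one, and the sketch of any interval starting at $c$ is $I$. If $c<t$, the first walk either has outcome $\bot$, and then so does the joined walk, or its outcome is its endpoint, and then the joined walk has the outcome of the second one. In both cases this is the rule for drawing from a product of two sketches.

By induction, the outcomes of the walks in a bundle therefore form a sketch of its interval. Let $F_s$ be the product of these sketches over the list $\mathcal I_s$. For the same reason, given the bundles, the outcomes of the routes from $(u,s)$ are independent draws from row $u$ of $F_s$. Hence
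\[
Z_t(v)=\sum_sr_s\Samp(F_s)\one_v .
\]
Unrolling Algorithm~\ref{alg:sum} with $B=2$ shows that $Y=\sum_sr_sF_s$ is exactly $\textsc{Sum}(0,l)$. We write
\[
Z_t(v)-z_t(v)=\bigl(R_{0,l}(v)-z_t(v)\bigr)+\bigl(Y(v)-R_{0,l}(v)\bigr)+\bigl(Z_t(v)-Y(v)\bigr).
\]
The first term has mean zero by~\eqref{eq:z}. The second has mean zero given $r$, and the third has mean zero given $r$ and the bundles. So $\E Z_t(v)=z_t(v)$, and the three variances add up.

For $a<b\le s$ and $u\in V$, the quantity $R_{a,b}Q_{b,s}\one_u$ is a sum of independent random variables with values in $[0,1/T]$, one for each new edge. By~\eqref{eq:z}, its mean $y$ satisfies $y\le\psi_s(u)\le2\tau$. Its variance is at most $y/T$. Since $1/T\le\tau$, its second moment is at most
\begin{equation}\label{eq:second}
y^2+y/T\le3\tau y .
\end{equation}
In particular, the first term has variance at most $z_t(v)/T$.

By~\eqref{eq:second}, every $R_{a,b}$ is $3\tau$-spread at time $b$. By Lemma~\ref{lem:sum} with $B=2$ and $h=\one_v$, the second term has variance at most $24(J+1)^2\tau z_t(v)/\lambda$.

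Since $r_s=R_{s-1,s}$, the bound~\eqref{eq:second} also gives $\E[r_s(u)^2]\le3\tau\,\E r_s(u)$. The matrix $F_s$ is independent of $r$ and has expectation $Q_{s,l}$. By~\eqref{eq:samp}, the third term has variance at most
\[
\frac1\lambda\sum_{s,u}\E[r_s(u)^2]\,Q_{s,l}(u,v)\le\frac{3\tau}\lambda\,z_t(v).
\]

Altogether, $\Var Z_t(v)\le\bigl(1/T+27(J+1)^2\tau/\lambda\bigr)z_t(v)$. By the choice of $T$ and $\lambda$, each of the two summands in parentheses is at most $\delta^2\tau'/128$.
\end{proof}

\paragraph{Success probability.}
By Lemma~\ref{lem:explore} and a union bound, with high probability every light node satisfies $|\bar Z-z|\le(\delta/4)\sqrt{\tau'z}$, where $\bar Z=\bar Z_t(v)$ and $z=z_t(v)$. If $z\le\tau'/8$, then $\bar Z<\tau'/4$ and the node stays light. If $z>\tau'/8$, then $|\bar Z-z|\le\delta z$. By~\eqref{eq:zmu}, every node that becomes heavy thus satisfies the first line of~\eqref{eq:inv} for $j+1$. Moreover, every light node with $z\ge\tau'/2$ becomes heavy, because $\delta\le1/2$. So a node that stays light has $\mu_t(v)\le2z<\tau'$, by~\eqref{eq:delta} and~\eqref{eq:zmu}. This proves~\eqref{eq:inv} for $j+1$.

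With high probability, then, \eqref{eq:inv} holds for $j=K$. The claimed accuracy follows from~\eqref{eq:delta} and $\Gamma^{-K}\le\theta/n$.

\paragraph{Round complexity.}
A stored walk is kept as one record per position, so it need not fit on one machine. The route systems are built in $O(\log l)$ rounds. A call to \textsc{Explore} takes $O(1)$ rounds, as follows. Each stored walk finds its first heavy node. Each route looks up this information for its at most $J$ walks, and sends its weight $r_s(v)/\lambda$ to those walks that it enters before meeting a heavy node. Each stored walk adds up the weights that it receives, and credits the sum to its nodes after the initial one and before the first heavy one. Finally, the credits and the values $r_s(v)$ are summed by node. The total is $O(\log l+K)=O(\log l+k)$ rounds.

\paragraph{Space requirement.}
The route systems take $\tO(m+n\lambda l)$ space. Under~\eqref{eq:inv} we have $\|\hmu_t\|_1\le2$, so a call to \textsc{Explore} draws at most $(n+4T)l$ new edges. We stop if it would draw more. As $n\lambda+T=\tO(n^{1+1/k}/\theta^3)$, the space is as claimed. All weights are binary fractions that gain $O(\log n)$ bits per stage, so the arithmetic is exact with $\poly(\log n)$ bits per number. This completes the proof of Lemma~\ref{lem:loads}.\qed

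\subsection{Sampling Walks Given the Distributions: Proof of Theorem~\ref{thm:walks}}

Let $n'\in[n,2n)$ and $N'\in[N,2N)$ be powers of two, and let $\sigma(v)=N_v/(2N')+1/(2n')$. Then $\|\sigma\|_1\le1$, $\sigma(v)\ge1/(4n)$, and $\sigma(v)\ge N_v/(4N)$. With $\mu_t=\sigma P^t$, define for $0\le i\le J$
\[
\nu_i=\sum_{j=i}^J2^{J-j}\sum_{\substack{0\le t<2^j\\2^i\mid t}}\mu_t .
\]
The coefficients in this sum add up to $(J-i+1)2^{J-i}$. Separating the term $j=i$ gives
\begin{equation}\label{eq:nu}
\nu_J=\sigma,\qquad\nu_i=\nu_{i+1}\bigl(I+P^{2^i}\bigr)+2^{J-i}\sigma\quad(i<J).
\end{equation}
In particular, $\nu_i(v)\ge2^{J-i}/(4n)$.

\paragraph{Budgets.}
Let $\zeta=1/(J+1)$. Apply Lemma~\ref{lem:loads} with $\theta=\zeta/(16J+20)$, and define $\hat\nu_i$ like $\nu_i$ with $\hmu$ in place of $\mu$. With high probability,
\[
|\hat\nu_i(v)-\nu_i(v)|\le\theta\Bigl(\nu_i(v)+\frac{(J+1)2^{J-i}}n\Bigr)\le\theta(4J+5)\,\nu_i(v)=\frac\zeta4\,\nu_i(v).
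\]
Let $\Lambda=\max\{4N,\;Cn\zeta^{-2}\log n\}$ for a large constant $C$, and let $\Lambda_i=(1+\zeta)^{2(J-i)}\Lambda\le e^2\Lambda$. We set the budgets $n_i(v)=\lceil(1+\zeta/3)\Lambda_i\hat\nu_i(v)\rceil$. Since $\Lambda_i\nu_i(v)\ge\Lambda/(4n)\ge3/\zeta$, with high probability
\begin{equation}\label{eq:budget}
\Lambda_i\nu_i\le n_i\le(1+\zeta)\Lambda_i\nu_i\qquad\text{for all $i$.}
\end{equation}

\paragraph{Stitching.}
We now double as in~\cite{LMOS20}. Pool $i$ consists of $n_i(v)$ numbered walks of length $2^i$ from each vertex $v$. Pool $0$ consists of new independent random outedges. To form pool $i+1$, each vertex $v$ takes its first $n_{i+1}(v)$ walks in pool $i$ as \emph{first halves}, and keeps the others as \emph{continuations}. The first halves that end at $u$ are numbered in a fixed order, and the $p$-th of them is extended by the $p$-th continuation of $u$. At the end we output the first $N_v$ walks from each $v$ in pool $J$. The algorithm reports failure if a vertex has too few walks at any point, or if it would exceed its space bound.

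\paragraph{Distribution of the output.}
Fix the budgets, which are computed with separate randomness. We may assume that $n_0(v)\ge\dots\ge n_J(v)\ge N_v$ for all $v$, as otherwise the algorithm fails. Consider an idealized run in which a vertex that is short of continuations is given additional independent random walks. Suppose that its pool $i$ consists of independent random walks. Given the first halves, the continuations that are used are distinct and were selected without being inspected. So they are independent random walks from the required vertices, and pool $i+1$ again consists of independent random walks. The real run agrees with the idealized one unless it fails. Hence it is an imperfect sampler.

\paragraph{Success probability.}
Assume~\eqref{eq:budget}. Then $n_J(v)\ge4N\sigma(v)\ge N_v$, and by~\eqref{eq:nu} the budgets do not increase with $i$. In the idealized run, the number of walks that $v$ has to supply from pool $i$ is $n_{i+1}(v)$ plus the number of first halves that end at $v$. This is a sum of independent $0/1$ variables. By~\eqref{eq:nu} and~\eqref{eq:budget}, its expectation is
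\[
\bigl(n_{i+1}(I+P^{2^i})\bigr)(v)\le U:=(1+\zeta)\Lambda_{i+1}\nu_i(v).
\]
We have $(1+\zeta)U=\Lambda_i\nu_i(v)\le n_i(v)$ and $U\ge\Lambda/(4n)$. By the Chernoff bound, $v$ runs short with probability at most $\exp(-\zeta^2U/3)\le n^{-C/12}$. A union bound over $v$ and $i$ shows that the algorithm succeeds with high probability.

\paragraph{Round complexity and space requirement.}
Each pool is formed in $O(1)$ rounds by numbering and lookups. Under~\eqref{eq:budget}, pool $i$ occupies space $O(2^i\Lambda\|\nu_i\|_1)=O(\Lambda Jl)=\tO((n+N)l)$. Adding the cost of Lemma~\ref{lem:loads}, where $1/\theta=O(\log^2n)$, gives the bounds of Theorem~\ref{thm:walks}.\qed

\subsection{Lower Bound}\label{sec:lower}

We use the \conj{} conjecture in its usual form, as stated for example in~\cite{CC22}: for every constant $\gamma<1$, no algorithm with polynomially many machines of space $O(n^\gamma)$ distinguishes one cycle of length $n$ from two cycles of length $n/2$, with high probability, in $o(\log n)$ rounds. This is a stronger assumption than the version with linear total space in~\cite{LMOS20}. As in~\cite{LMOS20,BDE19}, the idea is that a fast algorithm for short distances could be iterated.

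\begin{lemma}\label{lem:power}
Let $L=L(p)\le p$ tend to infinity, and let $\gamma<1$. Suppose that, for every permutation $g$ of $p$ elements and every $1\le d\le L$, one can compute $g^d$ with high probability in $o(\log L)$ rounds, using polynomially many machines of space $O(p^\gamma)$. Then the conjecture is false.
\end{lemma}

\begin{proof}
Given one or two cycles, consider the $p=2n$ ordered pairs of adjacent vertices. Let $f$ map $(u,v)$ to $(v,w)$, where $w$ is the other neighbor of $v$. There are two cycles if and only if $f^{n/2}$ is the identity. Write $n/2$ in base $L$, start with the identity $g$, and for each digit $d$, from the most significant one, replace $g$ by $f^d\circ g^L$. This computes $f^{n/2}$ in $O(\log n/\log L)\cdot o(\log L)=o(\log n)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(i)]
In the graph with edges $v\to g(v)$, the only walk of length $l$ from $v$ lists $g^d(v)$ for all $d\le l$. Run the algorithm $O(\log p)$ times in parallel, take the majority, and apply Lemma~\ref{lem:power} with $L=\min\{l(p),p\}$.
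\end{proof}

\section{PageRank}\label{sec:pr}

We solve a slightly more general problem. Let $Q\ge0$ have row sums at most $1-\eps$, and let $f\ge0$ satisfy $\|f\|_1\le\eps$. Let $\pi=\sum_{t\ge0}fQ^t$ be the solution of $\pi=f+\pi Q$. Then $\pi\ge0$, $\|\pi\|_1\le1$, and $\pi Q\le\pi$. PageRank is the case $Q=(1-\eps)P$ and $f=\eps\sigma$.

\subsection{The Algorithm}

Let $B$, $l=2^J$, and $\lambda$ be the least powers of two such that
\[
B>n^{1/(3k)},\qquad l\ge\eps^{-1}\ln(2B),\qquad\lambda\ge32(J+1)^2B^2 .
\]
Let $K=\lceil C\log_Bn\rceil$ for a large constant $C$. We use Section~\ref{sec:sketch} with $Q_t=Q$ and $\psi_t=\pi$ for all $t$.

\begin{algorithm}[ht]
\begin{algorithmic}[1]
\Function{PageRank}{$Q,f$}
\State Build in parallel the sketches for $K$ independent calls to \textsc{Sum} with branching factor $B$.
\State $x\gets0$
\For{$j\gets1,\dots,K$}
\State Compute $f+xQ-x$, and let each of $r_1,\dots,r_l$ be this vector.
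\State $x\gets x+\textsc{Sum}(0,l)$, using the $j$-th set of sketches.
\EndFor
\State \Return $x$
\EndFunction
\end{algorithmic}
\caption{Approximating the solution of $\pi=f+\pi Q$.}\label{alg:pr}
\end{algorithm}

\begin{lemma}\label{lem:contract}
After $j$ iterations of Algorithm~\ref{alg:pr}, $\E[((\pi-x)h)^2]\le B^{-j}\,\pi h^2$ for every $h$.
\end{lemma}

\begin{proof}
For $j=0$ this is the Cauchy--Schwarz inequality. Suppose that it holds after $j$ iterations, and let $e=\pi-x$ and $\eta=B^{-j}$. Apply the hypothesis to $Q^th$. By~\eqref{eq:cs} and $\pi Q\le\pi$,
\begin{equation}\label{eq:prop}
\E[(eQ^th)^2]\le\eta\,\pi(Q^th)^2\le(1-\eps)^t\eta\,\pi h^2\qquad\text{for all $t\ge0$.}
\end{equation}
In the next iteration, $r_s=f+xQ-x=e-eQ$ for every $s$. The partial sums telescope:
\[
R_{a,b}=\sum_{i=0}^{b-a-1}(e-eQ)Q^i=e-eQ^{b-a}.
\]
Hence $R_{a,b}Q^{t-b}=eQ^{t-b}-eQ^{t-a}$ for $t\ge b$. By~\eqref{eq:prop} with $h=\one_v$, the vector $R_{a,b}$ is $4\eta$-spread at time $b$. The sketches of this iteration are independent of $e$, so Lemma~\ref{lem:sum} applies to $Y=\textsc{Sum}(0,l)$ with $\rho=4\eta$.

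The new error is $e-Y=eQ^l-(Y-R_{0,l})$, and its second part has mean zero given $e$. Therefore
\[
\E[((e-Y)h)^2]\le\Bigl((1-\eps)^l+\frac{16B(J+1)^2}\lambda\Bigr)\eta\,\pi h^2\le\Bigl(\frac1{2B}+\frac1{2B}\Bigr)\eta\,\pi h^2 .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pr}}

Denote the true PageRank vector by $\pi^*$. To keep the arithmetic exact, we obtain $Q$ and $f$ by rounding the entries of $Q^*=(1-\eps)P$ and $\eps\sigma$ down to multiples of $2^{-w}$. Then
\[
(\pi^*-\pi)(I-Q^*)=(\eps\sigma-f)+\pi(Q^*-Q),
\]
and so $\|\pi^*-\pi\|_1\le2n2^{-w}/\eps$. This is at most $n^{-c}/2$ for a suitable $w=O(\log n)$. We run Algorithm~\ref{alg:pr} on $Q$ and $f$. A draw from a row of $Q$ is made by locating a random $w$-bit fraction among the prefix sums of that row.

\paragraph{Success probability.}
Summing Lemma~\ref{lem:contract} over $h=\one_v$ gives $\E\|\pi-x\|_2^2\le B^{-K}\le n^{-C}$, and hence $\E\|\pi-x\|_1^2\le n^{1-C}$. By Markov's inequality, $\|\pi-x\|_1>n^{-c}/2$ has probability at most $4n^{2c+1-C}$.

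\paragraph{Round complexity.}
The sketches are built in $O(\log l)=O(\log\log n+\log1/\eps)$ rounds. An iteration takes $O(1)$ rounds for the residual and $O(1)$ rounds for each of the $D$ levels of \textsc{Sum}. We have $K=O(k)$ and
\[
D=\lceil\log_Bl\rceil=O\Bigl(1+\frac{k\log(1/\eps)}{\log n}\Bigr).
\]
The total of $O(\log l+KD)$ rounds is the claimed bound.

\paragraph{Space requirement.}
On each level of \textsc{Sum}, the lengths of the sketched intervals add up to at most $Bl$. Since $K,D,J=O(\log n)$, all sketches are built in space
\[
O(m+KDB\,n\lambda l)=\tO(m+nB^3/\eps)=\tO(m+n^{1+1/k}/\eps).
\]
An iteration multiplies one vector by $Q$, and at most $2l$ vectors by one sketch each. This involves $O(m+n\lambda l)$ numbers, all of them binary fractions. Each iteration adds at most $w+D\log\lambda$ fractional bits. It adds $O(\log l)$ integer bits, because sketches are substochastic and hence $\|\textsc{Sum}(0,l)\|_1\le l\|r_1\|_1$. So $\poly(\log n)$ bits per number suffice.\qed

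\medskip
The sketches do not depend on $\sigma$. Once they are built, every further personalization vector, chosen independently of them, costs only $O(KD)$ rounds. For constant $k$ this is $O(1)$.

\subsection{Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(ii)]
Suppose that such an algorithm exists for machines of space $O(n^\gamma)$. Fix $\delta\in(0,1/4]$ with $\gamma(1+\delta)<1$. Given a permutation $g$ of $p$ elements, let
\[
n=\lceil3p^{1+\delta}\rceil,\qquad\eps=\eps(n),\qquad L=\Bigl\lfloor\min\Bigl\{p^\delta,\frac{\ln p}{8\eps}\Bigr\}\Bigr\rfloor .
\]
Since $2\le1/\eps\le\poly(n)$, we have $\log L=\Omega(\log\log n+\log1/\eps)$.

Let $1\le d\le L$, and let $s$ be one of the $p$ elements. We build a graph from which $g^d(s)$ can be read off. It has vertices $(v,t)$ for all elements $v$ and $0\le t\le d$, edges $(v,t)\to(g(v),t+1)$ for $t<d$, and a loop at every sink $(v,d)$. We add $p$ vertices whose only edge leads to $(s,0)$, and pad with isolated loops to $n$ vertices.

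The PageRank of a sink is $\frac1n\sum_u(1-\eps)^{\mathrm{dist}(u)}$, where $u$ ranges over the vertices that reach the sink and $\mathrm{dist}(u)$ is the distance to it. For the sink $(g^d(s),d)$ this is at least
\[
\frac pn(1-\eps)^{d+1}\ge\frac pn\,e^{-4\eps d}\ge\frac{\sqrt p}n .
\]
For every other sink it is at most $(d+1)/n\le2p^{1/4}/n$. So a constant-factor approximation identifies $g^d(s)$.

We run the algorithm for all $s$ in parallel, $O(\log p)$ times each, and take majorities. This computes $g^d$ with high probability in $o(\log L)$ rounds, on polynomially many machines of space $O(p^{\gamma(1+\delta)})$. By Lemma~\ref{lem:power}, the conjecture is false.
\end{proof}

We now turn to the factor $n^{1/k}$. A \emph{shortcut} is a pair $(u,v)$ such that $v$ is reachable from $u$. A \emph{shortcut algorithm of size $s$ and depth $d$} first chooses at most $s$ shortcuts. It may use randomness and unlimited computation, and it knows $G$ and $\eps$ but not $\sigma$. It then receives $\sigma$. The only restriction on its output is that it vanishes at all vertices that cannot be reached from the support of $\sigma$ by at most $d$ of the chosen shortcuts.

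For constant $\eps$, Algorithm~\ref{alg:pr} is a shortcut algorithm of size $\tO(m+n^{1+1/k})$ and depth $K(D+1)=O(k)$. Its shortcuts are the edges of $G$ and the nonzero entries of the sketches. The next theorem shows that this tradeoff is optimal up to the constant in the depth and logarithmic factors. The proof is a counting argument on the butterfly, of the kind used for transitive-closure spanners in~\cite{BGJ12}.

\begin{theorem}\label{thm:shortcut}
Let $\eps\le1/2$. For infinitely many $n$ there is a graph with $n$ vertices and outdegree at most $2$ with the following property. If a shortcut algorithm of depth $d$ has $\ell_1$-error at most $n^{-2}$ with probability at least $1/2$ for every $\sigma$, then its size is $\Omega(n^{1+1/d}/\log^2n)$.
\end{theorem}

\begin{proof}
Take the vertex set $\{0,1\}^q\times\{0,\dots,q\}$, so that $n=(q+1)2^q$. For $t<q$, the vertex $(y,t)$ has edges to $(y,t+1)$ and $(y',t+1)$, where $y'$ is $y$ with bit $t+1$ flipped. The vertices on level $q$ have loops. Call the vertices on level $0$ sources and those on level $q$ sinks.

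If $\sigma$ is concentrated on a source, then every sink has PageRank $(1-\eps)^q2^{-q}\ge4^{-q}>n^{-2}$. So the output must be nonzero at all sinks. In expectation, therefore, at least $4^q/2$ source--sink pairs are joined by a path of at most $d$ chosen shortcuts. Each such path contains a shortcut that climbs at least $q/d$ levels. A shortcut from level $a$ to level $b$ is reachable from $2^a$ sources and reaches $2^{q-b}$ sinks. If $b-a\ge q/d$, it thus serves at most $2^{q-q/d}$ pairs. Hence the size is at least $2^{q(1+1/d)}/2=\Omega(n^{1+1/d}/\log^2n)$.
\end{proof}

\section{PRAM Implementation}

\begin{proof}[Proof of Corollary~\ref{cor:pram}]
Run the algorithm of Theorem~\ref{thm:walks} with $k=\log n$, so that $n^{1/k}=2$. It has $O(\log n)$ rounds and handles $\tO(m+(n+N)l)$ records in each. A round consists of a constant number of sorts, prefix sums, and batched lookups, together with $\poly(\log n)$ operations per record. We never use the memory of a machine for anything larger. Sorting~\cite{Col88} and prefix sums~\cite{LF80} of $p$ records take depth $O(\log p)$ and work $O(p\log p)$, and lookups reduce to them. The bounds on depth and work follow.
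\end{proof}

\end{document}
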